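# The fusion Schwartz space computes local L-factors at arbitrary depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bezrukavnikov, Braverman, Finkelberg and Kazhdan defined a space $\mathcal S_\rho$ of functions on a split reductive group over $\mathbb F_q((t))$ and conjectured that its zeta integrals compute local $L$-factors. They proved this for the subspaces generated by spherical and by Iwahori-equivariant sheaves. We treat the whole space and all irreducible representations, in every positive characteristic. The zeta integrals are always rational, and their poles are bounded by the $L$-factor. For tempered representations their greatest common divisor is exactly the $L$-factor.

## 1. Introduction

Let $k=\mathbb F_q$ have characteristic $p$, and put $O=k[[t]]$, $F=k((t))$. Let $G$ be a split connected reductive group and $\chi$ a character of $G$. Let $(\rho,V)$ be a representation of $G^\vee$ on which $\chi^\vee$ has positive weights. After rescaling $s$, we may assume that $\chi$ is primitive. Fix $\overline{\mathbb Q}_\ell\cong\mathbb C$ and put $\mathcal H=C_c^\infty(G(F))$.

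To a simple perverse sheaf $\mathcal F$ on the loop group, [BBFK] attaches a function $f_{\mathcal F}=\sum_{n\ge0}f_{\mathcal F,n}$ with $f_{\mathcal F,n}\in\mathcal H$ (see §3). These functions span $\mathcal S_\rho$. For an irreducible smooth representation $\pi$, let $\mathcal I(\pi)$ be the span of the integrals
$$\int_{G(F)} f(g)\,\langle\pi(g)v,\check v\rangle\,|\chi(g)|^s\,dg,\qquad f\in\mathcal S_\rho .$$
Put $\pi_s=\pi\otimes|\chi|^s$ and $\pi'=\pi\otimes\mathrm{sgn}$, where $\mathrm{sgn}$ is the parity character of [BBFK, §2.4].

### The L-factor

Let $\sigma_\pi$ be the semisimple Genestier–Lafforgue parameter of $\pi$. Put
$$W_\pi=\rho\circ\sigma_{\pi'},\qquad D_\pi(T)=\det(1-T\,\mathrm{Fr}\mid W_\pi^{I_F}),\qquad \Gamma_\pi(T)=D_\pi(qT)/D_\pi(T).$$
Up to a monomial, $\Gamma_\pi$ is the inverse $\gamma$-factor.

We recover the $L$-factor by the usual recipe of Shahidi. Write $\pi$ as the Langlands quotient of $\mathrm{Ind}(\tau\otimes\nu)$, with $\tau$ tempered on a Levi subgroup and $\nu$ unramified. Decompose $V=\bigoplus V_j$ under the connected centre of the dual Levi, so that $\nu$ acts on $V_j$ by a scalar $\nu_j$. Write the function $\Gamma$ of $(\tau,V_j)$, still using the character $\mathrm{sgn}$ of $G$, as $P^1_j/P_j$ in lowest terms with constant terms $1$. Set
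$$P_\pi(T)=\prod_jP_j(\nu_jT),\qquad P^1_\pi(T)=\prod_jP^1_j(\nu_jT),\qquad L(s,\pi',\rho)=P_{\pi_s}(1)^{-1}.$$
Then $\Gamma_\pi=P^1_\pi/P_\pi$. This is the Artin $L$-factor, with monodromy, for any correspondence that refines $\sigma_\pi$ and respects temperedness and the Langlands classification. For $p>3$ such a refinement is constructed in [GHS].

### Previous results

The main conjecture of [BBFK, §2.5] has four parts:

1. $\mathcal H\subset\mathcal S_\rho$.
2. The zeta integrals converge for $\mathrm{Re}\,s\gg0$ and are rational.
3. $L(s,\pi',\rho)$ generates $\mathcal I(\pi)$.
4. $\mathcal S_\rho^{K\times K}$ is spanned by the functions of $K\times K$-equivariant sheaves.

That paper proves the conjecture for the standard representation of $GL_n$. For general $(G,\rho)$, its main theorem gives (1)–(3) with $\mathcal S_\rho$ replaced by the span of the functions of $G(O)$- or Iwahori-equivariant sheaves, for $\pi$ having a corresponding fixed vector. Part (4) is left open even for these two subgroups. I know of no later progress on $\mathcal S_\rho$.

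Getz et al. [G+] and Hsu–Yao [HY] construct Schwartz spaces spectrally, by prescribing poles and assuming a local Langlands correspondence. Hsu and Yao prove the analogue of (3) for their space. These results do not apply to the geometrically defined $\mathcal S_\rho$.

### New results

**Theorem.** *The following hold for all $G,\rho,\chi$ and $q$ as above.*

**(a)** *$\mathcal H\subset\mathcal S_\rho$.*

**(b)** *For every irreducible $\pi$, the zeta integrals converge absolutely for $\mathrm{Re}\,s\gg0$ and are rational in $q^{-s}$. The space $\mathcal I(\pi)$ is a fractional ideal, and*
$$\{1,\ \Gamma_{\pi_s}(1)\}\subset\mathcal I(\pi)\subset L(s,\pi',\rho)\,\mathbb C[q^{\pm s}].$$

**(c)** *$L(s,\pi',\rho)$ generates $\mathcal I(\pi)$ for every tempered $\pi$. More generally, it does so whenever $P_{\pi_s}(1)$ and $P^1_{\pi_s}(1)$ have no common zero.*

**(d)** *Let $K$ be a connected bounded pro-algebraic subgroup of the loop group containing a congruence subgroup, for example a parahoric or congruence subgroup. Then $\mathcal S_\rho^{K\times K}$ is spanned by the $f_{\mathcal F}$ with $\mathcal F$ simple and $K\times K$-equivariant.*

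**(e)** *Let $\mathcal F$ be bi-equivariant under the $m$-th congruence subgroup $K_m$, with $m\ge1$. View $D(T)$ as a polynomial over the Bernstein centre. Then $D(T)\sum_nf_{\mathcal F,n}T^n$ is a polynomial of degree at most $4(m+2)(\dim V)^2+\dim V$.*

This proves parts (1), (2) and (4) of the conjecture, and part (3) for tempered representations of any depth. For non-tempered $\pi$ that fail the coprimality condition in (c), I prove only the inclusions in (b).

The proof sends the local sheaves, by an exact functor, to kernels of operators on cusp forms over $k(t)$. Several ideas are borrowed:

- Proposition 3 adapts the cleanness theorem of Sawin–Templier [ST], using affine generic characters as in [HNY].
- Deducing vanishing of sheaves from the Langlands correspondence follows [FGV].
- The moment argument in Proposition 7 is Katz's method [K], applied to character twists by Sawin [S].

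## 2. Cited results and a conductor bound

Write $k_r=\mathbb F_Q$ with $Q=q^r$. Weil sheaves are allowed. We freely use geometric Satake, Weil II, and the standard theory of perverse sheaves and nearby cycles. We also use the following results.

**(I1)** ([VL]; [GL, Théorèmes 0.1, 1.1 and the remark following].) The map $\pi\mapsto\sigma_\pi$ is intrinsic to the local field, hence equivariant under its automorphisms. It is compatible with twisting and parabolic induction. The functions $\pi\mapsto\operatorname{tr}\rho\sigma_\pi(w)$ lie in the Bernstein centre. A cuspidal automorphic representation $\Pi$ has a semisimple global parameter whose local semisimplifications are the $\sigma_{\Pi_x}$. Where $\Pi$ is unramified, this parameter is unramified and matches the Satake parameter.

**(I2)** ([LL].) An irreducible local system on a curve over $k$ is pure of some real weight.

**(I3)** (Orthogonality, [K, Ch. 1].) For perverse sheaves $A,B$, pure of weight $0$ on a scheme $Y$ of finite type,
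$$\sum_{y\in Y(k_r)}t_A(y)\overline{t_B(y)}=\operatorname{tr}\big(\mathrm{Fr}^r\mid\mathrm{Hom}_{\bar k}(B,A)\big)+O(Q^{-1/2}).$$
By Lang's theorem this extends to quotient stacks by connected groups, with points weighted by $1/|\mathrm{Aut}|$.

**(I4)** ([DH, Théorème 4.6].) Let $\tau$ be a representation of the Weil group of $F$ with all slopes equal to $\beta>0$. Let $\psi_F$ be a nontrivial additive character. There is $y\in F^\times$ such that $\varepsilon(\tau\otimes\eta,\psi_F)=\eta(y)\varepsilon(\tau,\psi_F)$ for all characters $\eta$ of slope $<\beta/2$.

**(I5)** ([GT, Theorem 1.4].) A reductive subgroup $H\subset GL_d$, possibly disconnected, with $d\ge5$ and $\dim\mathrm{End}_H((\mathbb C^d)^{\otimes4})\le24$, contains $SL_d$.

Fix a nontrivial character $\psi$ of $k$. We need a conductor bound that is independent of $q$.

**Lemma 1.** *If $\pi^{K_m}\ne0$ with $m\geq1$, then all slopes of $W_\pi$ are less than $4(m+2)\dim V$.*

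*Proof.* Let $\mathrm{Aut}_m$ be the group of $k$-automorphisms $\alpha$ of $F$ with $\alpha(t)/t\in1+t^mO$. By the Cartan decomposition, it preserves every double coset of $K_m$. It therefore fixes the class of $\pi$, and so that of $W_\pi$.

Let $\tau$ be the part of $W_\pi$ of maximal slope $\beta>0$, and put $n=\dim\tau$. For a differential $\omega\neq0$, apply (I4) to $\psi(\mathrm{Res}(\cdot\,\omega))$. The resulting $y_\omega$ is unique modulo $1+t^{\lceil\beta/2\rceil}O$, and $y_{a\omega}=a^ny_\omega$. Hence the $n$-differential $y_\omega^{-1}\omega^{\otimes n}$ is $\mathrm{Aut}_m$-invariant modulo $1+t^{\lceil\beta/2\rceil}O$.

It remains to show that no nonzero $\vartheta=g\,(dt/t)^n$ is invariant modulo $1+t^BO$, where $B=(2n-1)(m+2)$. We use induction on $n$.

For $\alpha(t)=t+t^{j+1}$ we have
$$\alpha^*\vartheta/\vartheta=1+(\operatorname{val}g+nj)t^j+\cdots.$$
If $p\nmid n$, the displayed coefficient is nonzero for $j=m$ or $j=m+1$. So invariance already fails modulo $1+t^{m+2}O$.

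Suppose $p\mid n$ and $\vartheta$ is invariant. Then $d\log g$ is invariant modulo $t^BO\,dt/t$. The case $n=1$ forces $d\log g\in t^{B-m-1}O\,dt/t$, so $g\in g_1^p(1+t^{B-m-1}O)$ for some $g_1$. Then $g_1(dt/t)^{n/p}$ is invariant to order $(B-m-1)/p\ge(2n/p-1)(m+2)$, contradicting the induction hypothesis. ∎

Fix $m\ge1$ and put $c=4(m+2)(\dim V)^2$. This bounds the Swan conductor of $W_\pi$ at level $K_m$, over every field $k_r((t))$. Let $\mathcal H_m$ be the Hecke algebra of $K_m$, with unit $e_m=1_{K_m}$.

## 3. The local sheaves

Let $I$ be a finite set, whose elements we call *legs*. The stack $\mathrm{Hk}_I$ classifies:

- a point $x\in\mathbb A^I$;
- two $G$-bundles $\mathcal P_1,\mathcal P_2$ on the formal neighbourhood of $\Delta=[0]+\sum[x_i]$, trivialized modulo $t^m$;
- an isomorphism $\gamma:\mathcal P_2\to\mathcal P_1$ away from $\Delta$.

It is the quotient of the level-$m$ Beilinson–Drinfeld Grassmannian by a pro-smooth group scheme with connected fibres. Complexes on $\mathrm{Hk}_I$ are equivariant complexes on that Grassmannian with support of finite type. Perversity is understood after the shift $[|I|]$, here and for the global complexes built from them. Let $\star$ denote $!$-convolution.

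Label each leg by $V$ or $V^*$. Let $j$ be the affine open embedding of the locus where all $x_i\neq0$. On this locus let $\mathcal B_I$ be the fusion product of the Satake sheaves of the labels. It is pure of weight $0$ and carries its usual action of the label-preserving permutations. For $\mathcal F$ perverse on $\mathrm{Hk}_\emptyset=K_m\backslash LG/K_m$, put
$$\mathcal M^!_I(\mathcal F)=j_!(\mathcal F\star\mathcal B_I)\ \twoheadrightarrow\ \mathcal M_I(\mathcal F)=j_{!*}(\mathcal F\star\mathcal B_I).$$
Both families have permutation-equivariant isomorphisms
$$\mathcal M_I\cong\mathcal M_{I\setminus J}\star\mathcal B_J\quad\text{on the locus where }x_i\ne0\text{ for all }i\in J.\tag{1}$$
For $j_{!*}$, we must see that the right side is an intermediate extension. Near a point whose nonzero legs form the set $J'$, it is the external product $\mathcal M_{I\setminus J'}\boxtimes\mathcal B_{J'}$, which is one.

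A *system* is a sequence of $S_n$-equivariant complexes $\mathcal M_n$ on $\mathrm{Hk}_n$, with all labels $V$, satisfying (1). Let $f_{\mathcal M}(T)\in\mathcal H_m[[T]]$ have as its $n$-th coefficient the trace function of $(\mathcal M_n|_{x=0})^{S_n}$.

For the system $\mathcal M_n(\mathcal F)$ we write $f_{\mathcal F}(T)=\sum f_{\mathcal F,n}T^n$. Intermediate extension commutes with finite direct image, so $f_{\mathcal F}(1)$ is the function of [BBFK], normalized as in their §4.1. Every $\mathcal F$ occurs for large $m$. By the positivity of $\chi^\vee$, we have $|\chi|\ll q^{-n}$ on the support of $f_{\mathcal F,n}$.

**Lemma 2.** *Let $\delta$ be the unit object on $\mathrm{Hk}_\emptyset$. If all legs have the same label, then $\mathcal M_I(\delta)=\mathcal M^!_I(\delta)$.*

*Proof.* Suppose the label is $V$; otherwise use $\chi^{-1}$. On each component of the support of $\mathcal B_I$, the map of line bundles $\chi(\gamma)$ has divisor $\sum d_i[x_i]$ with all $d_i>0$. Its value at $0$ is $1$. Both conditions are closed, and together they force $x_i\ne0$. ∎

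Thus $f_\delta=e_m$. Translating $\delta$ gives every $1_{gK_m}$, which proves **(a)**.

## 4. An exact global functor

### A cuspidal condition at infinity

Fix a maximal torus $\mathsf T$, opposite maximal unipotent subgroups $U,U^-$, and root subgroups $x_\beta$. Put $u=1/t$. For $M\ge2$, let $J_M$ be the $M$-th congruence subgroup at $\infty$. Then $J_M/J_{M+2}=u^M\mathfrak g[u]/u^{M+2}$.

Let $\Sigma$ consist of the simple roots and the lowest roots of the simple factors. Put $n_\beta=M$ for the former and $n_\beta=M+1$ for the latter. Let $\lambda:J_M/J_{M+2}\to\mathbb G_a$ be the sum, over $\beta\in\Sigma$, of the coefficients of $u^{n_\beta}e_\beta$. We use two facts.

- **(G1)** Every noncentral cocharacter pairs positively with some $\beta\in\Sigma$.
- **(G2)** If $i$ lies in the standard Iwahori subgroup, $\beta\in\Sigma$ and $\operatorname{val}_\infty h=n_\beta$, then $a\mapsto\lambda(i\,x_\beta(ah)\,i^{-1})$ is a nonzero linear form.

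The first holds because $\Sigma$ spans the root space and satisfies a relation with positive coefficients. For the second, $\mathrm{Ad}(i)$ rescales $u^{n_\beta}e_\beta$ and adds terms of greater affine height in the same simple factor, which $\lambda$ kills.

### The functor

Let $\mathcal Y$ be the stack of $G$-bundles on $\mathbb P^1$ trivialized on $m[0]+(M+2)[\infty]$. Let $X$ classify $\mathcal P_1,\mathcal P_2\in\mathcal Y$, a point $x\in\mathbb A^I$, and an isomorphism $\gamma:\mathcal P_2\to\mathcal P_1$ off $\Delta$ that lies in $J_M$ at $\infty$. Smooth-locally on $\mathcal P_1$, this is the product of $\mathcal Y$, the Grassmannian, and $J_M/J_{M+2}$.

For $\mathcal M$ on $\mathrm{Hk}_I$, let $\mathcal N$ be its pullback to $X$ tensored with $\mathcal L_\psi(\lambda(\gamma))$. Shift and twist $\mathcal N$ so that perversity and weights are preserved. We replace $X$ by a bounded closed part containing the support. Then $\mathsf p:X\to\mathcal Y^2\times\mathbb A^I$ is affine. Put $\mathbb H(\mathcal M)=\mathsf p_!\mathcal N$.

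**Proposition 3.** *For every $\mathcal M$ we have $\mathsf p_!\mathcal N\cong\mathsf p_*\mathcal N$. Hence $\mathbb H$ is t-exact and preserves purity.*

*Proof.* The second assertion follows from the first by Artin vanishing and Weil II. For the first we work over $\bar k$.

*Step 1: compactification.* Choose a $G_{\rm ad}$-module $R$ such that the closure $\overline G$ of $G_{\rm ad}$ in $\mathbb P(\mathrm{End}\,R)$ is the wonderful compactification [BK, §6.1]. Then $\overline G$ is covered by translates of an open cell $\Omega=U^-\times\overline{\mathsf T}\times U$. Points of $\overline{\mathsf T}$ commute with $\mathsf T$. The image of a non-invertible point of $\overline{\mathsf T}$ is the top weight space in $R$ of a noncentral dominant cocharacter $\mu$. That space is fixed by the group $U_\mu$ generated by the root subgroups with $\langle\alpha,\mu\rangle>0$.

The isomorphism $\gamma$ gives a section $\varphi$ of $\mathcal Hom(R_{\mathcal P_2},R_{\mathcal P_1})(l\Delta)$, for a fixed large $l$. The map from $X$ to the linear scheme of such sections is affine, and we claim that it is proper.

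Suppose $\varphi$ extends over a discrete valuation ring. Then $\gamma_{\rm ad}$ extends. For each character $\theta$ of $G$, the divisor of $\theta(\gamma)$ off $\Delta$ is a multiple of the special fibre. It is zero because $\theta(\gamma)(\infty)=1$. Since $G\to G_{\rm ad}\times G^{\rm ab}$ is finite, $\gamma$ extends. So the map is finite.

Let $\overline X$ be the reduced closure of its image in the projective completion $\{[\varphi:s]\}$, and let $\jmath:X\to\overline X$ be the resulting map. It suffices to show that $\jmath_*\mathcal N$ has zero stalk at every $\bar k$-point $\xi$ with $s=0$.

At $\xi$ we have $\varphi\ne0$ and $\det\varphi=s^{\dim R}=0$. Hence, in suitable rational trivializations of $\mathcal P_1$ and $\mathcal P_2$, the class $[\varphi]$ is a non-invertible point of $\overline{\mathsf T}(\bar k(t))$. Let $\mu$ be its cocharacter. Choose $z\in\mathbb A^1\setminus\Delta$ at which these trivializations and this map to $\overline{\mathsf T}$ are regular, and $\varphi(z)\neq0$.

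*Step 2: moving $\xi$ without changing the stalk.* Let $Z$ classify points of $\overline X$ with $z\notin\Delta$ and $\varphi(z)\ne0$, together with trivializations of both bundles on the formal disc at $z$ in which $[\varphi]$ takes values in $\overline{\mathsf T}$.

If we only require values in $\Omega$, we get an open part of an $L^+G\times L^+G$-torsor over $\overline X$. This open part equals $L^+U^-\times Z\times L^+U$. Therefore $Z\to\overline X$ is pro-smooth.

Reglue both bundles at $z$ by $\mu(t-z)^n$. This element commutes with $\varphi$, so regluing is an automorphism of $Z$. It lifts to $Z\times_{\overline X}X$. It preserves the pullback of $\mathcal N$, because it changes nothing near $\Delta$ or $\infty$. By smooth base change, the stalk of $\jmath_*\mathcal N$ at $\xi$ is isomorphic to the stalk at the reglued point $\xi_n$, for every $n\in\mathbb Z$.

*Step 3: automorphisms of $\xi_n$.* Let $g\in G(\bar k((u)))$ compare the rational trivialization of $\mathcal P_1$ with a lift of its level structure at $\infty$. By the Iwasawa decomposition and density, $g=iwb$, with $i$ in the Iwahori subgroup, $w$ normalizing $\mathsf T$, and $b\in U(\bar k(t))$. By (G1), there is a root $\alpha$ with $\langle\alpha,\mu\rangle>0$ and $w\alpha\in\Sigma$. For $h\in\bar k(t)$ put
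$$v(a)=b^{-1}x_\alpha(ah)\,b\in U_\mu(\bar k(t)),\qquad a\in\mathbb G_a .$$
Allowing $h$ a pole of high order at $z$, we can arrange the following:

- $v(a)$ is a regular automorphism of $\mathcal P_1$ off $z$, trivial modulo $t^m$;
- at $\infty$ it lies in $J_M$, and $\lambda(v(a))=\kappa a$ with $\kappa\ne0$, by (G2).

For suitable $n$, conjugation by $\mu(t-z)^n$ removes the pole at $z$. Then $v(a)$ is an automorphism of the reglued bundle $\mathcal P_1$, and $v(a)\varphi=\varphi$.

Changing the level structure of $\mathcal P_1$ at $\infty$ by $v(a)$ therefore defines a map $\mathbb G_a\to\overline X$ isomorphic to the constant map $\xi_n$. But $\jmath_*\mathcal N$ is equivariant for such changes against $\mathcal L_\psi(\pm\lambda)$. So its pullback to $\mathbb G_a$ is both constant and a constant complex tensored with $\mathcal L_\psi(\pm\kappa a)$. The stalk is therefore zero. ∎

### Integrating over the legs

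Let $N$ be prime to $p$. Call a complex $\mathcal G$ on $S\times\mathbb A^1$ or $S\times\mathbb G_m$ *clean* if the $!$- and $*$-extensions of $\mathcal G\otimes\mathcal L_\psi(\pm x^N)$ across $x=\infty$ agree. Let $H_V$ be the Hecke functor from complexes on $S\times\mathcal Y$ to complexes on $S\times\mathcal Y\times\mathbb G_m$.

**Lemma 4.** *If $N$ is large in terms of $M$ and $V$, then $H_V\mathcal G$ is clean for all $S$ and $\mathcal G$.*

*Proof.* Extend the Hecke correspondence over $x=\infty$ by forgetting the level structure at $\infty$ of the source bundle. It remains proper over the target, so it suffices to prove cleanness on the correspondence.

After a smooth base change, the source bundle is trivial on a Zariski neighbourhood of $\infty$ [DS, Theorem 2]. Apart from parameters, the correspondence then has local coordinates $(w,g,\kappa)$. Here $w=1/x$. The Laurent polynomial loop $g$ ranges over one of finitely many charts of the support of the Satake sheaf. The element $\kappa\in G(\bar k[u]/u^{M+2})$ is the level structure of the target. For $w\ne0$, the level structure of the source is $g(u-w)\kappa$. Our complex is $\mathcal L_\psi(\pm w^{-N})$ tensored with a complex that depends only on $g$, on $g(u-w)\kappa$, and on the parameters.

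For $a\in\mathbb A^1$ put
$$w'=w(1+aw^N),\qquad \kappa'=g(u-w')^{-1}g(u-w)\,\kappa .$$
Modulo $u^{M+2}$, the entries of $g(u-w)^{\pm1}$ have poles in $w$ of order at most some $n_0(M,V)$. If $N>2n_0$, then $\kappa'$ is regular at $w=0$ and equals $\kappa$ there. So $(w,g,\kappa,a)\mapsto(w',g,\kappa')$ is smooth near $w=0$ and equals the projection on $w=0$.

This map preserves $g$ and $g(u-w)\kappa$. The function $w'^{-N}-w^{-N}$ is regular and restricts to $-Na$ on $w=0$. Let $\mathcal C$ be the restriction to $w=0$ of the $*$-extension. Smooth base change gives $\mathcal C\boxtimes\overline{\mathbb Q}_\ell\cong\mathcal C\boxtimes\mathcal L_\psi(\mp Na)$, so $\mathcal C=0$. ∎

For each $M$, fix $N>4(M+4)\dim V$, prime to $p$, such that Lemma 4 holds for $V$ and $V^*$.

A *twist* is a sheaf $E=E_1\otimes\mathcal L_\psi(\pm x^N)$ on $\mathbb A^1$, where $E_1$ satisfies these conditions:

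- it is tame, and lisse at $\infty$;
- its stalk at $0$ is the trivial one-dimensional Frobenius module;
- étale locally, it is a direct sum of lisse sheaves and extensions by zero of lisse sheaves.

The last condition makes tensoring with $E$ t-exact. Unless stated otherwise, we use the *basic twist*: $\mathcal L_\psi(x^N)$ for legs labelled $V$, and $\mathcal L_\psi(-x^N)$ for legs labelled $V^*$.

Declare some legs *active*. Let $\mathbb K(\mathcal M)$ be the $!$-direct image, along the active legs, of $\mathbb H(\mathcal M)$ tensored with a twist in each of them.

**Proposition 5.** *Suppose that for each active $i$, the restriction of $\mathcal M$ to $x_i\neq0$ has the form $\mathcal M'\star\mathcal B_{\{i\}}$. Then $\mathbb K$ is t-exact and preserves purity on the triangulated category generated by the simple perverse constituents of $\mathcal M$.*

*Proof.* Cleanness is equivalent to the vanishing of unipotent nearby cycles at $\infty$, and that functor is t-exact. So the constituents of a clean complex are clean. On clean complexes, the twisted $!$- and $*$-direct images along $\mathbb A^1$ agree. They are therefore t-exact and preserve purity.

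Now integrate one leg at a time. Consider the complex obtained from $\mathbb H(\mathcal M)$ before integrating leg $i$. By base change, on $x_i\ne0$ it lies in the image of a Hecke functor, so Lemma 4 shows that it is clean. By Proposition 3 and induction, the preceding steps are exact on the constituents of $\mathcal M$. They send those constituents to subquotients of the perverse cohomology of this clean complex, which are again clean. ∎

With $n$ active legs labelled $V$, write $\mathbb K_n=\mathbb K^{S_n}$.

## 5. Vanishing

Let $\theta_M$ be the function $\psi\circ\lambda$ on $J_M$, extended by zero. By (G1), (G2) and the Iwasawa decomposition, it is nontrivial on the intersection of $J_M$ with the unipotent radical of any proper parabolic subgroup. So convolution with $\theta_M$ projects automorphic functions into the cuspidal spectrum.

Let $\mathcal A_M$ be the set of unitary cuspidal representations $\Pi$ over $k(t)$ that are unramified on $\mathbb G_m$ and satisfy $\Pi_0^{K_m}\ne0$ and $\Pi_\infty(\theta_M)\ne0$. Let $W$ be the local system on $\mathbb G_m$ attached by (I1) to $\rho$ and $\Pi\otimes\prod_x\mathrm{sgn}_x^{\deg x}$.

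By Lemma 1, all slopes of $W\otimes E$ at $\infty$ equal $N$. Hence its $L$-function on $\mathbb G_m$ is the polynomial
$$L_E(T)=\det\big(1-T\,\mathrm{Fr}\mid H^1_c(\mathbb G_{m,\bar k},W\otimes E)\big).$$
By the Grothendieck–Ogg–Shafarevich formula and Lemma 1, its degree has a bound $d_E$ valid for all $\Pi$ and over all $k_r$. For the basic twist we write $L(T)$. In that case
$$\deg L=N\dim V+\mathrm{Sw}_0W,\qquad d_E=N\dim V+c.\tag{2}$$

Let $\mathcal M$ be a system. By (1) and the trace formula, the trace function of $\sum T^n\mathbb K_n(\mathcal M_n)$ is, up to a fixed constant, the kernel $\sum_{\gamma\in G(k(t))}\Phi(g_1^{-1}\gamma g_2)$ of right convolution by a product function $\Phi$. Its factors are $f_{\mathcal M}(T)$ at $0$, $\theta_M$ at $\infty$, and the generating series of the Satake functions of $\mathrm{Sym}^\bullet(V\otimes E_x)$ at the other places $x$. This operator kills the spectrum outside $\mathcal A_M$. On the vectors of $\Pi\in\mathcal A_M$ that are unramified on $\mathbb G_m$, it acts by
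$$L_E(T)\cdot\Pi_0(f_{\mathcal M}(T))\otimes\Pi_\infty(\theta_M).\tag{3}$$
Legs labelled $V^*$ contribute a second $L$-function in the same way.

We will also use the usual Poincaré series observation.

**(P)** Fix a compact set in the product of the local groups at the places $0$ and $1$. For large $M$, the only $\gamma\in G(k(t))$ that lies in this set, lies in $J_M$, and is integral elsewhere is $\gamma=1$.

In particular, if $0\ne h\in\mathcal H_m$, then for all large $M$ the kernel of $h\otimes\theta_M$ is not identically zero on $g_1=1$.

**Proposition 6.** *Let $I$ consist of $n$ active legs labelled $V$ and any number of inactive legs. If $n>d_E$, then $\mathbb K_n(\mathcal M_I(\mathcal F))=0$.*

*Proof.* By Proposition 5, this is a quotient of the perverse sheaf $\mathbb K_n(\mathcal M^!_I(\mathcal F))$. Fix a $k_r$-rational position of the inactive legs. The trace function of the latter sheaf is then the kernel of a Hecke operator multiplied by the coefficient of $T^n$ in $L_E$. That coefficient is zero. A perverse sheaf whose trace functions vanish over every $k_r$ is zero. ∎

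## 6. Bounding the poles

For $\Pi\in\mathcal A_M$, let $P_W$ and $P^1_W$ be the polynomials $\det(1-T\,\mathrm{Fr})$ on $H^0(I_F,W)$ and $H^1(I_F,W)$. The ratio $P^1_W/P_W$ depends only on the local semisimplification, so it equals $\Gamma_{\Pi_0}$.

**Proposition 7.** *Suppose the weights of $W$ lie in $(-\frac12,\frac12)$. Then $P_W(T)\,\Pi_0(f_{\mathcal F}(T))$ is a polynomial of degree at most $c+\deg P_W$.*

*Proof.* By (3) and Proposition 6, $L_E(T)\Pi_0(f_{\mathcal F}(T))$ is a polynomial for every twist $E$. By (2), $\Pi_0(f_{\mathcal F}(T))$ is therefore a rational function of degree at most $c$.

Let $j:\mathbb G_m\to\mathbb A^1$ be the inclusion. Suppose $P_W\Pi_0(f_{\mathcal F})$ has a pole at $T=\alpha^{-1}$. Then $\alpha$ is an inverse root of $L/P_W$, that is, an eigenvalue on $H^1_c(\mathbb A^1,j_*W\otimes\mathcal L_\psi(x^N))$. By Weil II its weight exceeds $\frac12$. The inverse roots of $P_W$ have weight less than $\frac12$.

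Fix a multiplicative character $\kappa$ of order $e\ge8$ over an extension of $k$. Let $k_r$ contain this extension. Let $h\in k_r[x]$ be squarefree of degree $e$, with $h(0)=1$. Push the Kummer sheaf $\mathcal L_\kappa(h)$ forward from $\mathbb A^1_{k_r}$ to $\mathbb A^1_k$. Let $E_1$ be the subsheaf obtained by replacing the stalk at $0$ by its line of Frobenius invariants. This defines a twist, and
$$L_E(T)=\det(1-T^r\mathrm{Fr}^r\mid W^{I_F})\cdot\det(1-T^r\mathrm{Fr}^r\mid\mathcal E_h),$$
where $\mathcal E_h=H^1_c(\mathbb A^1,j_*W\otimes\mathcal L_\psi(x^N)\otimes\mathcal L_\kappa(h))$. By weights, $\alpha^r$ is an eigenvalue on $\mathcal E_h$ for all such $r$ and $h$. We show that this is impossible.

After extending constants, $W$ is a sum of geometrically irreducible pure local systems $W_i$. On a dense open set of the space of polynomials $h$, the corresponding summands $\mathcal E_i$ are lisse and pure, of rank at least $5$.

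Normalize $W_i$ to weight $0$. Up to sign and a bounded error, the trace of $\mathcal E_i$ at $h$ is
$$\sum_{x\in k_r^\times}t_{W_i}(x)\psi(x^N)\kappa(h(x)).$$
Average the eighth power of its absolute value over all $h$ with $h(0)=1$ and $\deg h\le e$. The values of $h$ at up to eight distinct nonzero points are independent and uniformly distributed. So only those tuples contribute for which $\{x_1,\dots,x_4\}=\{x_5,\dots,x_8\}$ as multisets. The average is therefore at most
$$24\Big(\sum_x|t_{W_i}(x)|^2\Big)^4=(24+o(1))Q^4.$$
By (I3) and (I5), the geometric monodromy group of $\mathcal E_i$ contains the special linear group.

Return to the original normalization. Discard those $i$ for which the eigenvalues of $\mathcal E_i\otimes\alpha^{-\deg}$ are not $\ell$-adic units. By Chebotarev, $\det(1-g)$ vanishes on the monodromy group of the sum of the remaining sheaves $\mathcal E_i\otimes\alpha^{-\deg}$. The identity component of the geometric monodromy group is an irreducible variety, so the determinant on a single summand vanishes on it. This is false for a group containing the special linear group. ∎

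### Tempered representations

Let $\pi$ be tempered with $\pi^{K_m}\ne0$. Let $\pi_1$ be an unramified tempered representation at the place $1$.

By (P), the vector states of the Poincaré series of $e_m\otimes\theta_M$ converge, as $M\to\infty$, to the regular trace on $\mathcal H_m\otimes\mathcal H_{\rm sph}$. So $\pi\otimes\pi_1$ is weakly contained in the family of representations $\Pi_0\otimes\Pi_1$ with $\Pi\in\bigcup_M\mathcal A_M$. By [D, 3.4.10], each vector state of $\pi\otimes\pi_1$ on this algebra is a limit of vector states of a sequence $\Pi^{(i)}$ from the family.

Along this sequence, the Satake parameters at $1$ converge to that of $\pi_1$. By (I2), the weights of $W^{(i)}$ tend to $0$. Also $D_{\Pi_0^{(i)}}\to D_\pi$. Pass to a subsequence along which $P_{W^{(i)}}$ and $P^1_{W^{(i)}}$ converge, to $P^\circ$ and $P^{1\circ}$. Deligne's bounds on local weights give
$$\Gamma_\pi=P^{1\circ}/P^\circ,\quad\text{with inverse roots of modulus}\le1\text{ for }P^\circ\text{ and}\ge q\text{ for }P^{1\circ}.\tag{4}$$
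Thus $P^\circ$ is the reduced denominator of $\Gamma_\pi$.

Take coefficientwise limits in Proposition 7. We find that $P^\circ\pi(f_{\mathcal F}(T))$ and $D_\pi\pi(f_{\mathcal F}(T))$ are polynomials of degree at most $c+\dim V$. An element of $\mathcal H$ that acts by zero on all tempered representations is zero. This proves **(e)**.

### All irreducible representations

Let $\tau$ be a tempered representation of a Levi subgroup, and consider the series
$$\prod_jP_j(\nu_jT)\cdot\mathrm{Ind}(\tau\otimes\nu)(f_{\mathcal F}(T)).$$
For unitary $\nu$, the scalar factor is a multiple of the reduced denominator of $\Gamma$ and a divisor of $D$. So the series is a polynomial of degree at most $c+\dim V$. Its coefficients are regular functions of $\nu$, and the unitary $\nu$ are Zariski dense. The same therefore holds for all $\nu$.

Passing to Langlands quotients, we get, for every irreducible $\pi$,
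$$P_{\pi_s}(T)\,\pi_s(f_{\mathcal F}(T))\in\mathrm{End}(\pi^{K_m})[q^{\pm s},T].\tag{5}$$

A matrix coefficient is bounded by a multiple of a submultiplicative weight $\omega$ on $G(F)$. The linear recursion in (e) gives $\int|f_{\mathcal F,n}|\,\omega\le C^{n+1}$. Since $|\chi|\ll q^{-n}$ on the support of $f_{\mathcal F,n}$, the zeta integrals converge absolutely for $\mathrm{Re}\,s\gg0$.

Setting $T=1$ in (5) gives rationality and the upper inclusion in **(b)**. Translating $f$ shows that $\mathcal I(\pi)$ is a $\mathbb C[q^{\pm s}]$-module. It contains $1$ by (a).

## 7. A finiteness criterion

Let $\mathsf S_m\subset\mathcal H_m[[T]]$ be the $\mathbb C[T]$-span of the series $f_{\mathcal F}(T)$, for $\mathcal F$ simple on $\mathrm{Hk}_\emptyset$. Setting $T=1$ maps $\mathsf S_m$ into $\mathcal S_\rho$.

**Proposition 8.** *Let $\mathcal M$ be a system. Suppose that for every $M$ we have $\mathbb K_n(\mathcal M_n)=0$ whenever $n>N\dim V+c$. Then $f_{\mathcal M}(T)\in\mathsf S_m$.*

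*Proof.* Extend $\mathcal F\mapsto\mathcal M_n(\mathcal F)$ linearly from simple objects to the Grothendieck group. Define classes $A_0,A_1,\dots$ on $\mathrm{Hk}_\emptyset$ recursively, by requiring that the invariant parts of the fibres at $x=0$ of $\mathcal M_n$ and of $\sum_{j\le n}\mathcal M_{n-j}(A_j)$ have the same class. Then
$$f_{\mathcal M}(T)=\sum_{j\ge0}T^jf_{A_j}(T).$$
We must show that this sum is finite.

Pass to unordered legs by taking direct images and invariants. Regard $\mathcal M_{n-j}(A_j)$ as having $n$ legs by adding $j[0]$ to its divisor. By (1), the classes $\mathcal M_n$ and $\sum_j\mathcal M_{n-j}(A_j)$ have the same trace functions over every $k_r$. So they are equal.

The $j$-th term consists of simple objects that generically have exactly $j$ legs at $0$. Different terms therefore cannot cancel, and each term is a combination of constituents of $\mathcal M_n$. For $n>N\dim V+c$, Proposition 5 shows that $\mathbb K_n$ kills all these constituents.

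By (3), for every $\Pi\in\mathcal A_M$ the series $L(T)\Pi_0(f_{A_j}(T))$ is a polynomial of degree at most $N\dim V+c-j$. If it is nonzero, then (e) and (2) show that its degree is at least $N\dim V-\dim V$. So it vanishes for $j>c+\dim V$. This bound is independent of $M$, and (P) gives $f_{A_j}=0$ for such $j$. ∎

Let $\mathcal C,\mathcal C'$ be complexes on $\mathrm{Hk}_\emptyset$. The complexes $\mathcal C\star\mathcal M_n(\mathcal F)\star\mathcal C'$ form a system, because modifications at distinct points commute. By base change, their images under $\mathbb K_n$ are obtained from $\mathbb K_n(\mathcal M_n(\mathcal F))$ by Hecke functors at $0$. Propositions 6 and 8 therefore show that **$\mathsf S_m$ is an $\mathcal H_m$-bimodule**.

Now let $K\supset K_m$ be as in (d), and take both $\mathcal C$ and $\mathcal C'$ to be the constant sheaf on $K$. The loop group acts on either bundle by regluing at $0$, compatibly with intermediate extension. Since $K$ is connected, equivariance passes to perverse constituents. By induction, the classes $A_j$ above involve only $K\times K$-equivariant simple sheaves. So the $K\times K$-average of $f_{\mathcal F}$ is a finite combination of the functions of such sheaves. This proves **(d)**.

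## 8. Producing the poles

We show that $\Gamma(T)e_m\in\mathsf S_m[T^{-1}]$.

Let $\mathcal M_{a,b}=\mathcal M_I(\delta)$, where $I$ has $a$ legs labelled $V$ and $b$ legs labelled $V^*$. Let $f_{a,b}$ be the trace function of the $S_a\times S_b$-invariants of its fibre at $x=0$. Put
$$\Phi(T,T')=\sum_{a,b}f_{a,b}T^aT'^b.$$
Fix $b$, restrict the last $b$ legs to $0$, and take $S_b$-invariants. This gives a system. By Proposition 6 with $b$ inactive legs, it satisfies the hypothesis of Proposition 8. Hence:

**(A)** Each coefficient of $\Phi$ with respect to $T'$ lies in $\mathsf S_m$.

The same argument applies to $(V^*,\chi^{-1})$. Let $D'$ be the polynomial $D$ for $V^*$. Then (e) gives:

**(B)** Each coefficient of $D'(T')\Phi$ with respect to $T$ is a polynomial in $T'$.

For $\Pi\in\mathcal A_M$, write $L=\sum l_aT^a$ and $n=\deg L$. Let $L'=\sum l'_bT'^b$ be the $L$-function of the dual sheaf. Unitarity gives $l'_b=\overline{l_b}$. Poincaré duality, together with the boundary sequence at $0$, gives
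$$(qT)^nL'(1/qT)=l'_n\,L(T)\,\Gamma_{\Pi_0}(T).\tag{6}$$
Letting $T\to\infty$ yields
$$|l_n|^2=q^{\,n-\deg D_{\Pi_0}}.\tag{7}$$

Let $\mathcal Y_1\subset\mathcal Y$ be the open locus where the underlying bundle is trivial. It is a smooth, geometrically connected scheme. Apply $\mathbb K^{S_a\times S_b}$, with all legs active, to $\mathcal M_{a,b}$ and $\mathcal M^!_{a,b}$. Denote the restrictions to $\mathcal Y_1\times\mathcal Y$ by $\mathcal K_{a,b}$ and $\mathcal K^!_{a,b}$. Their supports are of finite type.

By Proposition 5, $\mathcal K_{a,b}[a+b]$ is perverse in the usual sense and pure of weight $a+b$. It is the quotient of $\mathcal K^!_{a,b}[a+b]$ by a subobject of smaller weights. By Lemma 2, the two sheaves agree if $ab=0$. Write $t_{a,b}$ and $t^!_{a,b}$ for their trace functions.

Let $d$ be the largest integer with $\mathcal K_{d,0}\ne0$, so $d\le N\dim V+c$. By (3), $\mathcal K^!_{a,b}$ vanishes if $a>d$ or $b>d$, and hence so does $\mathcal K_{a,b}$.

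**Proposition 9.** *Over $k$ we have $t_{a,d}=q^a\,t_{0,d-a}$ for $0\le a\le d$.*

*Proof.* Let $\|\cdot\|_r$ be the $L^2$-norm over $k_r$. Sum the spectral measures of the vectors $\overline{t_{0,0}(y,\cdot)}$ over $y\in\mathcal Y_1(k_r)$. This gives a positive measure $\mu_r$ on the set $\mathcal A_M$ for $k_r(t)$. By (3),
$$\|t^!_{a,b}\|_r^2=\int|l_al'_b|^2\,d\mu_r,$$
and likewise for linear combinations. By (I3), this integral is $O(Q^{a+b})$. Also $\deg L\le d$ almost everywhere.

An automorphism of the trivial bundle that is trivial at $0$ is the identity. So $\mathcal K_{0,0}$ is a rank one local system, suitably shifted, on the smooth connected subvariety $\mathcal Y_1\times J_M/J_{M+2}$. Hence the total mass of $\mu_r$ tends to $1$.

Call $\Pi$ *typical* if $\deg L=d$ and $D_{\Pi_0}=1$. By (7), $Q^{-d}|l_d|^2$ equals $1$ for typical $\Pi$ and is at most $1/Q$ otherwise. Therefore $\limsup Q^{-d}\|t_{d,0}\|_r^2\le1$.

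Since $\mathcal K_{d,0}$ is pure and nonzero, (I3) shows that it is geometrically simple. Applying (I3) again gives $Q^{-d}\|t_{d,0}\|_r^2\to1$. So the set $Z_r$ of atypical representations satisfies $\mu_r(Z_r)\to0$.

For typical $\Pi$, equation (6) says that $l_al'_d=Q^al'_{d-a}$. On $Z_r$ we have $|l'_d|^2\le Q^d$, and Cauchy–Schwarz gives
$$\int_{Z_r}|l_i|^2\,d\mu_r\le\mu_r(Z_r)^{1/2}\,\|t^!_{i,i}\|_r=o(Q^i).$$
It follows that
$$\|t^!_{a,d}-Q^at_{0,d-a}\|_r^2=o(Q^{a+d}).$$
By (I3), we may replace $t^!_{a,d}$ by $t_{a,d}$, since the two differ by constituents of smaller weight.

After normalization we thus have two perverse sheaves $A,B$, pure of weight $0$, with $\|t_A-t_B\|_r\to0$. Let $C$ be geometrically simple and pure of weight $0$. By (I3), the difference of the traces of $\mathrm{Fr}^r$ on $\mathrm{Hom}_{\bar k}(C,A)$ and $\mathrm{Hom}_{\bar k}(C,B)$ tends to $0$. The eigenvalues have modulus $1$, so this difference vanishes for every $r$.

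Finally, over $k$ we have $t_A=\sum_C\operatorname{tr}(\mathrm{Fr}\mid\mathrm{Hom}_{\bar k}(C,A))\,t_C$, with one $C$ from each geometric isomorphism class. The same holds for $B$. Hence $t_A=t_B$. ∎

Evaluate these kernels at $g_1=1$. For $\varphi\in\Pi\in\mathcal A_M$ unramified on $\mathbb G_m$, let $\Lambda(\varphi)$ be the value at $1$ of $\Pi(e_m\otimes\theta_M)\varphi$. Suppose $\Lambda$ is nonzero on $\Pi$. Then $n\le d$. Put $y=\Lambda(\Pi_0(\Phi)\varphi)\in\mathbb C[[T,T']]$.

By (3) and Proposition 9, the series $y\,L(T)L'(T')$ has degree at most $d$ in $T'$. Its coefficient of $T'^d$ is $(qT)^dL'(1/qT)\Lambda(\varphi)$. Using (6) and cancelling $L(T)$, we obtain
$$[T'^d]\big(y\,L'(T')\big)=l'_n\,(qT)^{d-n}\,\Gamma_{\Pi_0}(T)\,\Lambda(\varphi).$$

Fix a Bernstein component with $K_m$-fixed vectors, and let $e\in\mathcal H_m$ be its central idempotent. On this component the Swan conductor is constant. The polynomial $D'$ has constant degree $b$, and its leading coefficient $z$ is invertible in the Bernstein centre.

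Let $\Pi_0$ lie in this component. By (B), we may compare leading coefficients in $T'$ in the identity $(yD')L'=(yL')D'$. With $i=d-n$, this gives
$$[T'^{\,i+b}]\big(y\,D'(T')\big)=z\,(qT)^i\,\Gamma_{\Pi_0}(T)\,\Lambda(\varphi).$$
By (2), the integer $i$ depends only on $M$ and the component, and $0\le i\le c$. Such $\Pi$ exist for all large $M$, by (P). So one value of $i$ occurs for infinitely many $M$. Applying (P) to each coefficient of $T$, we get the local identity
$$e\cdot[T'^{\,i+b}]\big(D'(T')\,\Phi(T,T')\big)=z\,(qT)^i\,\Gamma(T)\,e .$$
The left side lies in $\mathsf S_m$, by (A) and the bimodule property. Summing over the finitely many components gives $\Gamma(T)e_m\in\mathsf S_m[T^{-1}]$.

Setting $T=1$, we conclude that $\Gamma_{\pi_s}(1)\in\mathcal I(\pi)$ for every irreducible $\pi$. This completes the proof of **(b)**.

If $P_{\pi_s}(1)$ and $P^1_{\pi_s}(1)$ are coprime, then $1$ and $\Gamma_{\pi_s}(1)$ generate $L(s,\pi',\rho)\,\mathbb C[q^{\pm s}]$. For tempered $\pi$, apply (4) to each summand $V_j$. Since $\chi^\vee$ has positive weight on $V_j$, the zeros of $P_{\pi_s}(1)$ have $\mathrm{Re}\,s\le0$ and those of $P^1_{\pi_s}(1)$ have $\mathrm{Re}\,s>0$. This proves **(c)** and the Theorem. ∎
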